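\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hh}{\mathfrak h}
\date{}
\begin{document}
\centerline{\huge The $a^4$ law for the recombination}
\vskip 0.3cm
\centerline{\huge of three bosons.}
\vskip 0.8cm

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract}: The zero energy rate of recombination of three identical bosons into a molecule and an atom is determined in the limit of large scattering length $a$. The pair potential has short range and a zero energy resonance. It may change sign and have deeply bound states. The rate is proved to be asymptotically $a^4$ times an explicit periodic function of $\log|a|$, which depends on the potential only through two numbers. This establishes the formulas predicted by the zero range theory, for both signs of $a$.

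\section{Introduction}

This article deals with three identical bosons of unit mass in $\RR^3$. Once the centre of mass is removed, their Hamiltonian is
\begin{align}
&H_\lambda=H_0+\lambda\mathcal V,\qquad H_0=-\Delta_x-\tfrac34\Delta_y,\qquad \mathcal V=\sum_{i<j}V(x_i-x_j),\label{ham}\\
&x=x_1-x_2,\qquad y=x_3-\tfrac12(x_1+x_2).\nonumber
\end{align}
We compute the rate at which three slow particles recombine into a bound pair and a free particle, when the scattering length $a$ of $\lambda V$ is large.

This process limits the lifetime of ultracold Bose gases. A rate proportional to $a^4$ was proposed by Fedichev, Reynolds and Shlyapnikov \cite{FRS}. Nielsen and Macek \cite{NM}, Esry, Greene and Burke \cite{EGB}, and Bedaque, Braaten and Hammer \cite{BBH} found that its coefficient oscillates with $\log|a|$, as a consequence of the effect discovered by Efimov \cite{Ef}. Braaten and Hammer described deeply bound molecules by means of one additional parameter \cite{BH}. Closed formulas are due to Petrov and to Macek, Ovchinnikov and Gasaneo \cite{MOG}; see also \cite{BH,GME,HHP}. The resonance predicted for $a<0$ gave the first experimental evidence of Efimov states \cite{Kr}.

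These predictions rest on numerical computations, on solvable models, or on replacing $V$ by a contact interaction with a boundary condition postulated at short distances. The rigorous theory of large scattering lengths has been concerned with bound states. Infinitely many of them were shown to exist in \cite{Ya,OS,Ta}, they were counted in \cite{So}, and zero range Hamiltonians are treated in \cite{MF,FFT,BFT}. For (\ref{ham}) we know of no proof of the predicted recombination rate, nor even of its order of magnitude.

\subsection{The recombination rate.}

We make two assumptions on the potential.
\begin{itemize}
\item[(V1)] $V$ is real and even, and $|V(x)|\le C(1+|x|)^{-5-\varepsilon_0}$ for some $\varepsilon_0>0$.
\item[(V2)] The even bounded solutions of $(-\Delta+V)u=0$ that vanish at infinity are the multiples of a single function, and that function is not in $L^2$.
\end{itemize}
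Repulsive cores of finite height and van der Waals tails are thus allowed. By (V2), $a=a(\lambda)$ behaves like a positive multiple of $(\lambda-1)^{-1}$ as $\lambda\to1$ (see Lemma \ref{two}). For $\lambda$ near $1$, the operator $-\Delta+\lambda V$ on even functions has $N\ge0$ negative eigenvalues $-\kappa_j^2$, $1\le j\le N$, counted with multiplicity, which stay away from zero. They are the deep molecules. For $\lambda>1$ there is also a shallow one, $-\kappa_0^2\sim-a^{-2}$. Let $\varphi_j$ be corresponding real orthonormal eigenfunctions.

Let $\Sigma$ be the sum over the three cyclic permutations of the particles. For $E\ge0$, $\omega\in S^2$ and $\epsilon>0$ we set
\begin{align*}
&p_j=\tfrac2{\sqrt3}(\kappa_j^2+E)^{1/2},\qquad \Phi_{j,\omega}=\Sigma\big[\varphi_j(x)e^{ip_j\omega\cdot y}\big],\\
&\Psi^\epsilon_{j,\omega}=\Phi_{j,\omega}-(H_\lambda-E-i\epsilon)^{-1}(H_\lambda-E)\Phi_{j,\omega}.
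\end{align*}
This makes sense because $(H_\lambda-E)\Phi_{j,\omega}\in L^2$. For momenta $P$ on the energy shell $H_0(P)=E>0$, the break up amplitude is
\begin{equation}\label{ampl}
T_{j,\omega}(P)=\lim_{\epsilon\downarrow0}\frac13\int_{\RR^6}e^{-iP\cdot(x,y)}\,\lambda\mathcal V\,\Psi^\epsilon_{j,\omega}\,dx\,dy,
\end{equation}
where the limit is taken in $L^2$ of the shell. This is the usual stationary expression of the scattering matrix \cite{Fa}, and we take it as a definition. By time reversal it is also the amplitude of recombination. If $\langle\cdot\rangle_E$ is the mean over the shell, the rate of recombination into the molecule $j$ is
\begin{equation}\label{rate}
\alpha_j(E)=\frac{p_j}{2\pi^2}\int_{S^2}\big\langle|T_{j,\omega}|^2\big\rangle_E\,d\omega .
\end{equation}
The normalization is that of \cite{BH}: in a thermal gas of density $n$, the number of events per unit volume and time is $n^3$ times the average of $\alpha_j$.

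\subsection{Main results.}

Let $s_0\approx1.00624$ be the positive root of $\sqrt3\,s\cosh(\pi s/2)=8\sinh(\pi s/6)$, and
$$C_0=128\pi^2(4\pi-3\sqrt3).$$

\begin{theo}\label{main1}
Assume {\rm(V1)} and {\rm(V2)}. There are $a_*>0$ and $\eta\in[0,\infty]$, depending only on $V$, with the following property. For every $\lambda>1$ close enough to $1$, the amplitudes {\rm(\ref{ampl})} exist for all small $E>0$, and so do the limits $\alpha_j=\lim_{E\downarrow0}\alpha_j(E)$. With $\Theta=s_0\log(|a|/a_*)$, as $a\to+\infty$,
\begin{align}
\frac{\alpha_0}{a^4}&=C_0\,\frac{\cos^2\Theta+\sinh^2\eta}{\sinh^2(\pi s_0+\eta)+\sin^2\Theta}+o(1),\label{shallow}\\
\frac1{a^4}\sum_{j=1}^N\alpha_j&=\frac{C_0}2\,\frac{\coth(\pi s_0)\sinh2\eta}{\sinh^2(\pi s_0+\eta)+\sin^2\Theta}+o(1).\label{deep}
\end{align}
If $N=0$ then $\eta=0$.
\end{theo}

\begin{theo}\label{main2}
Let $a_*$, $\eta$ and $\Theta$ be as in Theorem \ref{main1}, and $\lambda<1$. If $\eta=0$, restrict $\lambda$ to a set on which $|\sin\Theta|$ is bounded away from zero. For $\lambda$ close enough to $1$ the amplitudes and the limits $\alpha_j$ again exist and, as $a\to-\infty$,
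\begin{equation}\label{neg}
\frac1{a^4}\sum_{j=1}^N\alpha_j=\frac{C_0}2\,\frac{\coth(\pi s_0)\sinh2\eta}{\sinh^2\eta+\sin^2\Theta}+o(1).
\end{equation}
\end{theo}

When $\eta=\infty$ the right hand sides are understood as limits. Without deep molecules, (\ref{shallow}) shows that $\alpha_0/a^4$ oscillates between $0$ and $C_0/\sinh^2(\pi s_0)\approx67.1$, and repeats itself whenever $a$ is multiplied by $e^{\pi/s_0}\approx22.7$. For small $\eta>0$, (\ref{neg}) has peaks at $a=-a_*e^{n\pi/s_0}$. On a logarithmic scale they lie halfway between the minima of (\ref{shallow}).

The two parameters are defined in (\ref{param}) from the zero energy solution at $\lambda=1$. One has $\eta>0$ exactly when that solution emits some deep molecule; we do not claim that this happens for every $V$ with $N\ge1$. No hypothesis is made on the three body spectrum, and $0$ may be an eigenvalue of $H_1$.

At momenta of order $1/|a|$ the problem is governed by an integral operator that is homogeneous under dilations. We treat it as Escobedo \cite{Es}, following Balk and Zakharov \cite{BZ}, treats a linearized three waves kinetic equation. The Mellin transform leads to the equation $B(s+1)=-W(s)B(s)$, which is solved by a Cauchy integral. Liouville's theorem then gives all the solutions, and the poles of $B$ give their asymptotics. For contact interactions the same difference equation was solved by infinite products in \cite{GME}. The formulas above are therefore not new. Our contribution is the proof that they hold for the Hamiltonian (\ref{ham}).

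The zero range equation is solved in Section 2. Section 3 introduces the Faddeev equation at zero energy and studies it at $\lambda=1$. The two descriptions are matched in Section 4, where both theorems are proved. The estimates on the kernels and the limit $E\to0$ are left to the Appendix.

\section{The zero range equation. First properties.}

For a function $F$ on $\RR\times S^2$ let
$$
(\cK*F)(t,\omega)=\frac2{\sqrt3\,\pi^2}\int_\RR\int_{S^2}\frac{F(t',\omega')\,d\omega'\,dt'}{2\cosh(t-t')+\omega\cdot\omega'} .
$$
Given $\sigma=\pm1$, which will be the sign of $a$, and $b\in\CC$, we consider
\begin{equation}\label{zr}
Y=-\sigma b\,e^{-t}+\cK*\frac{Y}{1-\sigma e^{-t}-i0}.
\end{equation}
This is the equation of Skorniakov and Ter-Martirosian \cite{STM} at zero energy, with $t$ the logarithm of the momentum. By a solution we mean one for which $Y+\sigma be^{-t}$ is bounded and locally H\"older continuous.

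The operator $\cK$ commutes with the mean over $S^2$. On radial functions, that is, those independent of $\omega$, it is the convolution with
$$K(t)=\frac4{\sqrt3\,\pi}\log\frac{2\cosh t+1}{2\cosh t-1}.$$
For $z\ge2$ one has $\int_{-1}^1|(z+c)^{-1}-z^{-1}|\,dc\le(z^2-1)^{-1}\le4/(3z^2)$. Hence, if $F$ has mean zero on every sphere,
\begin{equation}\label{perp}
\sup_\omega|\cK*F|\le K^\perp*\sup_\omega|F|,\qquad K^\perp(t)=\frac4{3\sqrt3\,\pi\cosh^2t}.
\end{equation}
For $|\beta|\le11/10$,
\begin{equation}\label{perp2}
\int_\RR K^\perp(t)e^{\beta t}dt=\frac4{3\sqrt3}\,\frac\beta{\sin(\pi\beta/2)}<1 .
\end{equation}
The transform of $K$ is classical (cf. \cite{MF}, or (9) in \cite{GME}): for $|\re s|<1$,
$$
W(s):=1-\int_\RR K(t)e^{-st}dt=1-\frac8{\sqrt3}\,\frac{\sin(\pi s/6)}{s\cos(\pi s/2)} .
$$
Notice that $W(0)=-(4\pi-3\sqrt3)/(3\sqrt3)$, and that $W-1$ decays exponentially as $|\im s|\to\infty$.

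\begin{prop}\label{W}
The only zeros of $W$ in $|\re s|<2$ are $\pm is_0$. They are simple, and $w_1:=\frac d{d\tau}W(i\tau)|_{\tau=s_0}>0$.
\end{prop}

\begin{proof}
We have
$$w(s):=1-W(s)=\frac{4\pi}{3\sqrt3}\prod_{n\ge1}\frac{1-s^2/(6n)^2}{1-s^2/(2n-1)^2}.$$
For $s=i\tau$, $\tau>0$, each factor has a negative derivative in $\tau$, and $w$ goes from $w(0)>1$ to $0$. For real $s$, $w>1$ on $[0,1)$ and $w<0$ on $(1,2)$.

Let now $0<\re s<2$ and $\im s>0$. The angle $\vartheta(m)=-\arg(m^2-s^2)\in(0,\pi)$ decreases with $m>0$. So $\arg w=\sum_n(\vartheta(2n-1)-\vartheta(6n))$ is positive, and smaller than $\sum_n\vartheta(2n-1)=-\arg\cos(\pi s/2)$. The last angle is less than $\pi$, because $\im\cos(\pi s/2)<0$ throughout the region. Thus $w(s)$ is not real. The other quadrants follow by symmetry.
\end{proof}

\begin{prop}\label{B}
There is a meromorphic function $B$ on $-1<\re s<2$, without zeros, such that
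\begin{equation}\label{diff}
B(s+1)=-W(s)B(s),\qquad|\re s|<1 .
\end{equation}
Its only poles are simple poles at $is_0$ and $-is_0$, with residues $\gamma$ and $\bar\gamma$. On closed substrips, $|B(s)|e^{\pi|\im s|}$ and its inverse grow at most polynomially as $|\im s|\to\infty$. Moreover $|B(\frac12+i\tau)|\sim2\pi e^{-\pi|\tau|}$ as $|\tau|\to\infty$, and
\begin{equation}\label{const}
d:=\frac\pi{B(0)}=|W(0)|^{1/2}\sinh\pi s_0,\qquad|\gamma|^2=\frac\pi{w_1\sinh2\pi s_0}.
\end{equation}
\end{prop}

\begin{proof}
The function $\rho(s)=-(s^2+s_0^2)/W(s)$ is analytic without zeros in $|\re s|<1$, and is even and positive on the imaginary axis. Its logarithm is $O(\log(2+|s|))$ on closed substrips. For $0<\re s<1$ define
$$
\ell(s)=\frac12\int_\RR\log\rho(i\tau)\,\big[\cot\pi(s-i\tau)-\cot\pi(\tfrac12-i\tau)\big]\,d\tau .
$$
The bracket decays exponentially in $\tau$. By Plemelj's formulas the boundary values satisfy $\ell(s)=\ell(s+1)+\log\rho(s)$ on $\re s=0$. This relation continues $\ell$ analytically to $-1<\re s<2$. Also $\ell(\bar s)=\overline{\ell(s)}$. From
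$$\re\cot\pi(\xi+i\tau)=\frac{\sin2\pi\xi}{\cosh2\pi\tau-\cos2\pi\xi}$$
we obtain $\re\ell(i\tau)=\frac12\log\rho(i\tau)$, $\re\ell(\frac12+i\tau)=0$, and $\re\ell(s)=O(\log(2+|s|))$ on closed substrips. Now set
$$B(s)=\Gamma(s+is_0)\,\Gamma(s-is_0)\,e^{\ell(s)} .$$
Then (\ref{diff}) holds, and the bounds follow from Stirling's formula. Finally, (\ref{const}) follows from $|\Gamma(i\tau)|^2=\pi/(\tau\sinh\pi\tau)$, $\rho(0)=s_0^2/|W(0)|$ and $\rho(is_0)=2s_0/w_1$.
\end{proof}

All the solutions of (\ref{zr}) can now be described. We put
$$\theta=1\quad\hbox{if }\sigma=-1,\qquad\theta=e^{\pi s_0}\quad\hbox{if }\sigma=1.$$

\begin{prop}\label{IR}
Every solution $Y$ of {\rm(\ref{zr})} is radial. There is $c\in\CC$ such that $Y(t)=Ae^{is_0t}+A'e^{-is_0t}+o(1)$ as $t\to+\infty$, with
\begin{equation}\label{AA}
A=-d\,\gamma\,\theta^{-1}(c-ib\coth\pi s_0),\qquad A'=-d\,\bar\gamma\,\theta\,(c+ib\coth\pi s_0).
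\end{equation}
If $b=c=0$ then $Y=0$. If $\sigma=1$ then $|Y(0)|=d\,|c+ib|$.
\end{prop}

\begin{proof}
Suppose first that $\sigma=-1$. The non radial part of $Y$ is bounded, so it vanishes by (\ref{perp}) and (\ref{perp2}). Let $F=Y/(1+e^{-t})$ and $f=F-b$. Since $f=(K*F-b)/(1+e^{-t})$, we have $|f|\le C\min(1,e^t)$. Thus $\tilde f(s)=\int fe^{-st}dt$ is analytic in $0<\re s<1$. The equation reads
$$e^{-t}f+bW(0)=K*f-f .$$
The right hand side is $O(e^{\beta t})$ as $t\to-\infty$, for all $\beta<1$. Therefore
$$\Pi(s)=\int_{-\infty}^0(K*f-f)e^{-st}dt+\int_0^\infty e^{-t}fe^{-st}dt$$
is analytic in $|\re s|<1$ and bounded on closed substrips. The function $\Pi(s)+bW(0)/s$ equals $\tilde f(s+1)$ for $-1<\re s<0$, and equals $-W(s)\tilde f(s)$ for $0<\re s<1$. So $\tilde f$ extends to $0<\re s<2$ and satisfies (\ref{diff}). Its only singularity there is a simple pole at $s=1$, with residue $bW(0)$.

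As $B(1)=-W(0)B(0)$, the function $\tilde f/B+db\cot\pi s$ extends to an entire function of period $1$. It is $O(e^{3\pi|\im s|/2})$, hence constant by Liouville's theorem in the variable $e^{2\pi is}$. We conclude that
\begin{equation}\label{sol}
\tilde f(s)=-d\,B(s)\,(c+b\cot\pi s).
\end{equation}
In the inversion formula $f(t)=\frac1{2\pi i}\int\tilde f(s)e^{st}ds$, we move the contour from $\re s=\frac12$ to $\re s=-\frac12$. The pole at $0$ contributes $-b$, and the poles at $\pm is_0$ give (\ref{AA}).

Suppose now that $\sigma=1$. The kernel of $\cK$ is analytic for $|\im t|<\pi/3$, and is $O(e^{-|\re t|})$ on closed substrips. So $Y+be^{-t}$ is analytic and bounded for $|\im t|\le\pi/4$. The prescription $-i0$ allows us to lower the contour of integration in (\ref{zr}) to $\im t'=-\pi/8$. This extends $Y+be^{-t}$ further down. No pole of $(1-e^{-t'})^{-1}$ is met when the step is repeated, and we reach the strip $-5\pi/4\le\im t\le\pi/4$.

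Then $Y_-(t)=Y(t-i\pi)$ solves (\ref{zr}) with $\sigma=-1$. Its asymptotic form persists inside the strip by Vitali's theorem, and this gives (\ref{AA}) with $\theta=e^{\pi s_0}$. The function $f$ associated with $Y_-$ has a simple pole at $t=i\pi$, with residue $Y(0)$. Raising the contour that defines $\tilde f$ to $\im t=5\pi/4$, we find
$$\tilde f(s)=2\pi i\,Y(0)e^{-i\pi s}+O(e^{-5\pi|\tau|/4}),\qquad s=\tfrac12+i\tau,\ \tau\to-\infty .$$
In this limit $\cot\pi s\to i$. Comparison with (\ref{sol}) and Proposition \ref{B} gives $|Y(0)|=d|c+ib|$.
\end{proof}

The next lemma will describe the range of momenta between $1/|a|$ and $1$.

\begin{lem}\label{neck}
Let $I\ne\RR$ be a closed interval of length at least $10$, and $\beta\in\{\frac9{10},\frac{11}{10}\}$. Let $e(t)$ be the sum of $e^{-\beta|t-t_i|}$ over the finite end points $t_i$ of $I$. If $|G|\le1$ and $|G-\cK*(G\1_I)|\le e$ on $I\times S^2$, then there are numbers $A,A'$ such that
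$$|A|+|A'|\le C,\qquad|G-Ae^{is_0t}-A'e^{-is_0t}|\le Ce(t)\quad\hbox{on }I\times S^2.$$
The constant $C$ does not depend on $I$.
\end{lem}

\begin{proof}
The non radial part of $G$ is $O(e)$, by iteration of (\ref{perp}) and (\ref{perp2}). We may thus assume that $G$ is radial and vanishes outside $I$. Then $f=G-K*G$ is $O(e)$ on $I$, and is $O(e^{-{\rm dist}(t,I)})$ elsewhere. By Proposition \ref{W},
$$\frac1{W(s)}=1+\frac{c_1}{s^2+s_0^2}+\int_\RR J(t)e^{-st}dt,\qquad|J(t)|\le Ce^{-3|t|/2},$$
for some constant $c_1$. Let $t_0$ be the midpoint of $I$, or its infinite end. The function
$$G_1(t)=f(t)+J*f(t)+\frac{c_1}{s_0}\int_{t_0}^t\sin\big(s_0(t-t')\big)f(t')\,dt'$$
is bounded, is $O(e)$ on $I$, and satisfies $G_1-K*G_1=f$. The Fourier transform of the bounded function $G-G_1$ is then supported in $\{\pm s_0\}$. Hence $G-G_1=Ae^{is_0t}+A'e^{-is_0t}$, and the bound on $A,A'$ follows from $|G|\le1$.
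\end{proof}

\section{The Faddeev equation at zero energy.}

Let $\hh$ be the space of even functions in $L^2(\RR^3)$. Its scalar product is antilinear in the first factor, and $f\otimes g=f\langle g,\cdot\rangle$. Write $V=-Uv^2$ with $v=|V|^{1/2}$ and $U=\pm1$, and let $v_\xi=v\cos(\xi\cdot x)$. By (V1), the map $\xi\mapsto v_\xi\in\hh$ is bounded, Lipschitz, and of class $C^{1,\nu}$ for some $\nu>0$. For $\re k\ge0$ we define on $\hh$
$$M_\lambda(k)=\lambda^{-1}U-v(-\Delta+k^2)^{-1}v .$$
The scattering length is $a=-\langle v,M_\lambda(0)^{-1}v\rangle/(4\pi)$. For $\re k>0$,
\begin{equation}\label{tmat}
M_\lambda(k)^{-1}=\lambda U+\lambda^2Uv(-\Delta+\lambda V+k^2)^{-1}vU .
\end{equation}
The polar part of (\ref{tmat}) is $\sum_j\chi_j\otimes\chi_j/(k^2-\kappa_j^2)$, where $\chi_j=\lambda Uv\varphi_j$. By Rellich's theorem, the $\chi_j$ with $j\ge1$ may be chosen continuous in $\lambda$.

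The maps $\chi=Uvu$ and $u=(-\Delta)^{-1}v\chi$ identify $\ker M_1(0)$ with the space of solutions in (V2), and $u\in L^2$ exactly when $\langle v,\chi\rangle=0$ (cf. \cite{JK}). So $\ker M_1(0)$ is spanned by a real function $\chi$, which we normalize by $\langle v,\chi\rangle=\sqrt{4\pi}$.

\begin{lem}\label{two}
There are $k_0>0$, $c_2>0$, and a real $\kappa=\kappa(\lambda)\sim c_2(\lambda-1)$ with the following property. The function $Q_\lambda(k)=(k-\kappa)M_\lambda(k)^{-1}$ is Lipschitz on $[0,k_0]$, uniformly for $\lambda$ near $1$. It converges uniformly to $Q_1$ as $\lambda\to1$, and
$$Q_\lambda(k)=\chi\otimes\chi+O(k+|\kappa|).$$
In particular $a\kappa\to1$. For $\lambda>1$ one has $\kappa_0=\kappa$ and $\chi_0\otimes\chi_0=2\kappa Q_\lambda(\kappa)$.
\end{lem}

The proof is in the Appendix. Both theorems are invariant under a change of the unit of length. We may therefore assume that $k_0\ge2$. From now on $p_j$ is taken at $E=0$, unless another energy is specified. We fix $R\ge4$ with $2<p_j<R/2$ for $j\ge1$, and for both signs of $\lambda-1$ we write
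$$\sigma={\rm sign}\,\kappa,\qquad p_0=\tfrac2{\sqrt3}|\kappa|,\qquad L=-\log p_0 .$$

\subsection{The operator $\cT_\lambda$.}

After a Fourier transform in $y$, a function of $(x,y)$ that is even in $x$ becomes a function of $p\in\RR^3$ with values in $\hh$. Let $\cM_z$ be the multiplication by $M_\lambda((\frac34p^2-z)^{1/2})$. The operator $\cS_z=v(\Sigma-1)(H_0-z)^{-1}v$ has the kernel
$$S_z(p,q)=\frac1{4\pi^3}\,\frac{v_{q+p/2}\otimes v_{p+q/2}}{p^2+q^2+p\cdot q-z}.$$
We omit the index $z$ when $z=0+i0$. The poles of $\cM^{-1}$ are thus read as $(\frac34p^2-\kappa_j^2-i0)^{-1}$. Set $\cT_\lambda=\cS\cM^{-1}$. Three particles at rest are described by the Faddeev equation
\begin{equation}\label{fad}
h=h^0+\cT_\lambda h,\qquad h^0(p)=(2\pi)^3S(p,0)M_\lambda(0)^{-1}v .
\end{equation}
By Lemma \ref{two}, $h^0=4\sqrt3\,\pi\kappa^{-2}f_\lambda$, where
\begin{equation}\label{source}
f_\lambda(p)=-\frac{\sigma p_0}{p^2}\big(v+O(|p|+p_0)\big),\qquad\|f_\lambda(p)\|\le\frac{Cp_0}{p^2}.
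\end{equation}

Let $\Omega=\{\frac12\le|p|\le1\}$, and let $X_\lambda$ be the space with norm
$$\|h\|_\lambda=\sup_{0<r\le R}\frac{r^2}{r+p_0}\,\|h(r\,\cdot)\|_{C^{1/2}(\Omega)}+\|h\|_{L^2(|p|>R)} .$$
Here $p_0=0$ when $\lambda=1$. Notice that $\|f_\lambda\|_\lambda\le C$. A sequence \emph{converges locally} if it converges in $C^{1/2}(r\le|p|\le R)$ for every $r>0$, and in $L^2(|p|>R)$. The \emph{profile} of $h$ and its \emph{fluxes} are
$$G(t,\omega)=\frac{e^t}{\sqrt{4\pi}}\langle\chi,h(e^t\omega)\rangle,\qquad
\cF_j(h)=\frac{p_j}{2\pi^2}\int_{S^2}|\langle\chi_j,h(p_j\omega)\rangle|^2d\omega .$$
We also put $\cF=\sum_{j\ge1}\cF_j$.

\begin{prop}\label{T}
The following hold uniformly for $\lambda$ near $1$ and $\|h\|_\lambda\le1$.

{\rm(i)} Let $r\le R$ and $0<\nu\le\frac12$. If $g$ is H\"older continuous on $\RR^3$ and supported in $r\Omega$, then $|\int\langle g,\cM^{-1}h\rangle\,dq|\le C_\nu\,r\,\|g(r\,\cdot)\|_{C^\nu}$.

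{\rm(ii)} For $r\le R$, $\ r\|\cT_\lambda h(r\,\cdot)\|_{C^{3/4}(\Omega)}+\|\cT_\lambda h\|_{L^2(|p|>R)}\le C$.

{\rm(iii)} For $p=e^t\omega$ with $t\le0$,
\begin{equation}\label{model}
|p|\,\cT_\lambda h(p)=v\ \cK*\frac{G\,\1_{t<0}}{1-\sigma p_0e^{-t}-i0}+O(e^{9t/10}+p_0).
\end{equation}

{\rm(iv)} If $\lambda\ne1$, $\cT_\lambda$ is compact on $X_\lambda$. If $\lambda_n\to1$ and $\|h_n\|_{\lambda_n}\le1$, a subsequence of $\cT_{\lambda_n}h_n$ converges locally. If $h_n\to h$ locally, the limit is $\cT_1h$.
\end{prop}

\begin{prop}\label{thr}
Let $\lambda\ne1$ be near $1$, and suppose that $1-\cT_\lambda$ is injective on $X_\lambda$. Then {\rm(\ref{fad})} has a unique solution $h\in X_\lambda$. The amplitudes {\rm(\ref{ampl})} exist for small $E>0$, and $\alpha_j(E)\to\cF_j(h)$ as $E\downarrow0$.
\end{prop}

Both propositions are proved in the Appendix.

\subsection{The solutions for $\lambda=1$.}

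Let $\cN=\{h\in X_1:\ h=\cT_1h\}$. By (\ref{model}) and Lemma \ref{neck}, the profile of each $h\in\cN$ satisfies
\begin{equation}\label{UV}
G=A(h)e^{is_0t}+A'(h)e^{-is_0t}+O(e^{9t/10}),\qquad t\to-\infty .
\end{equation}

\begin{prop}\label{flux}
For all $h\in\cN$,
$$\cF(h)=\frac{4\sqrt3}\pi\,w_1\big(|A(h)|^2-|A'(h)|^2\big).$$
Consequently there is $\zeta\in\CC$ with $|\zeta|\le1$ such that $A'(h)=\zeta A(h)$ on $\cN$.
\end{prop}

\begin{proof}
Let $\phi=\cM^{-1}h$ and $0<r<1$. Only the poles of $\cM^{-1}$ contribute to the imaginary part of $\langle h,\phi\rangle$. Hence
$$\cF(h)=\frac6{(2\pi)^3}\im\int_{|p|>r}\langle h,\phi\rangle\,dp .$$
We insert $h=\cS\phi$. The region $|q|>r$ gives a real number, since $S(p,q)^*=S(q,p)$. So
$$\cF(h)=\frac6{(2\pi)^3}\im\iint_{|q|<r<|p|}\langle S(p,q)\phi(q),\phi(p)\rangle\,dq\,dp .$$
The part $|p|>1$ is $O(r)$. For $|p|\le1$, Lemma \ref{two} gives
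$$\phi(p)=\tfrac2{\sqrt3}\sqrt{4\pi}\,|p|^{-2}G\,\chi+O(|p|^{-1}).$$
We rescale $p$ and $q$ by $r$. The integrand is dominated by $Cp^{-2}q^{-2}(p^2+q^2)^{-1}$, which is integrable on $|q|<1<|p|$. If $G_0$ is the sum of the two exponentials in (\ref{UV}), it follows that, as $r\to0$,
$$\cF(h)=\frac{8\sqrt3}\pi\im\iint_{t'<\log r<t}K(t-t')\,\overline{G_0(t')}\,G_0(t)\,dt'\,dt+o(1).$$
The cross terms in $\overline{G_0(t')}G_0(t)$ have a real sum. The other two give $|A|^2-|A'|^2$ times $\int_0^\infty\tau K(\tau)\sin(s_0\tau)\,d\tau=w_1/2$. This proves the identity. As $\cF\ge0$, the linear forms $A$ and $A'$ satisfy $|A'|\le|A|$, and the last statement follows.
\end{proof}

If $A$ vanished identically on $\cN$ we would take $\zeta=0$; the proof of Theorem \ref{main1} shows that this does not occur. The parameters in the theorems are defined by
\begin{equation}\label{param}
e^{-2\eta}\,a_*^{-2is_0}=\zeta\,\frac\gamma{\bar\gamma}\,\Big(\frac{\sqrt3}2\Big)^{2is_0},
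\end{equation}
with $a_*=1$ if $\zeta=0$.

There may be solutions with $A=0$. The next result will show that they do not affect the rates.

\begin{prop}\label{zero}
Let $h\in\cN$ with $A(h)=0$, and $\phi=\cM^{-1}h$. Then $\phi\in L^2$ and, for some $\nu>0$,
\begin{equation}\label{dec}
\|\phi(r\,\cdot)\|_{C^\nu(\Omega)}\le Cr^{-19/20},\qquad0<r\le R .
\end{equation}
If $\int\langle\phi,U\phi\rangle\,dp=0$, then $h=0$.
\end{prop}

\begin{proof}
By Proposition \ref{flux}, $A'(h)=0$ and $\cF(h)=0$. So $\langle\chi_j,h\rangle$ vanishes on $|p|=p_j$, and $\phi$ is locally integrable. Then $h=\cS\phi$ is $C^{1,\nu}$ near these spheres, and $\phi$ is $C^\nu$ there.

For $|p|\le1$, (\ref{UV}) and (\ref{model}) give $\|h\|\le C|p|^{-1/10}$, and so $\|\phi\|\le C|p|^{-11/10}$. We use this to improve (\ref{model}). The contribution of $|q|>1$ to $\cS\phi$ is $C^{3/4}$ up to $p=0$. The contribution of $|q|<1$ differs from $|p|^{-1}v\,\cK*(G\1_{t<0})$ by
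$$\int_{|q|<1}\frac{n(p,q)\,dq}{p^2+q^2+p\cdot q},$$
where, by Lemma \ref{two},
$$\|n(p,q)\|\le C(|p|+|q|)|q|^{-11/10},\qquad\|n(p,q)-n(0,q)\|\le C|p||q|^{-11/10}.$$
The integrand differs from its value at $p=0$ by at most $C\min(|p|,|q|)\,|q|^{-31/10}$, whose integral is $O(|p|^{9/10})$. Hence, for some constant $c_3$,
$$G-\cK*(G\1_{t<0})=c_3e^t+O(e^{7t/4}),\qquad t\le0 .$$
Now $K(t)$ is a positive multiple of $e^{-|t|}$ up to $O(e^{-3|t|})$. Subtracting from $G$ a suitable multiple of $\1_{[-1,0]}$ therefore removes the term $c_3e^t$. Lemma \ref{neck} with $\beta=11/10$ then yields $G=O(e^{11t/10})$. By Lemma \ref{two},
$$\|\phi\|\le C|p|^{-2}|G|+C\|h\|\le C|p|^{-9/10}.$$
Interpolation with $\|\phi(r\,\cdot)\|_{C^{1/2}(\Omega)}\le Cr^{-2}$, $r\le1$, gives (\ref{dec}) for $\nu\le1/50$. In particular $\phi\in L^2$.

Finally, $\cM\phi=\cS\phi$ means that $U\phi=\mathcal B\phi$, with $\mathcal B=v\Sigma H_0^{-1}v$. This operator is bounded by Hardy's inequality. It is non negative, because $\Sigma/3$ is an orthogonal projection commuting with $H_0$. If $\int\langle\phi,U\phi\rangle\,dp=0$, then $\mathcal B\phi=0$, and so $\phi=0$.
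\end{proof}

\section{Solution of the recombination problem.}

For $\lambda\ne1$ we define
\begin{equation}\label{u}
u(\lambda)=\zeta\,\frac\gamma{\bar\gamma}\,\theta^{-2}e^{2is_0L}=\theta^{-2}e^{-2\eta+2i\Theta}+o(1).
\end{equation}
The second equality comes from (\ref{param}) and $a\kappa\to1$. For the values of $\lambda$ allowed in the two theorems, $u(\lambda)$ stays away from $1$ as $\lambda\to1$.

\begin{prop}\label{lim}
Let $\lambda_n\to1$ with $\sigma$ fixed and $u(\lambda_n)\to u\ne1$. Suppose that
$$h_n=b_nf_{\lambda_n}+\cT_{\lambda_n}h_n,\qquad\|h_n\|_{\lambda_n}\le C,\qquad b_n\to b,$$
and let $G_n$ be the profile of $h_n$. Along a subsequence the following hold.

{\rm(i)} $h_n$ converges locally to some $h_\infty\in\cN$, and $G_n(t-L_n,\omega)$ converges locally uniformly to a solution $Y$ of {\rm(\ref{zr})}.

{\rm(ii)} The constants of Proposition \ref{IR} for $Y$ satisfy
\begin{equation}\label{c}
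c=-ib\coth(\pi s_0)\,\frac{1+u}{1-u},\qquad|A|=|A(h_\infty)| .
\end{equation}

{\rm(iii)} If $b=0$, then $\|h_n\|_{\lambda_n}\to0$.
\end{prop}

\begin{proof}
The first limit in (i) exists by Proposition \ref{T}(iv), since $f_{\lambda_n}\to0$ locally. The translated profiles are bounded in $C^{1/2}$ on compact sets, so a subsequence converges in $C^{1/4}$ on compact sets. This suffices to pass to the limit in (\ref{model}) near the pole. Elsewhere the quotient in (\ref{model}) is bounded, and dominated convergence applies. With (\ref{source}) we obtain (\ref{zr}). By Proposition \ref{T}(ii), $Y+\sigma be^{-t}$ is bounded.

Let $I_n=[1-L_n,0]$ and $e_n(t)=e^{9t/10}+e^{-9(t+L_n)/10}$. On $I_n$, the source $|p|f_{\lambda_n}$ is $O(e^{-t-L_n})$. So are the contribution of $t'<1-L_n$ to (\ref{model}), and the difference between the denominator in (\ref{model}) and $1$. Hence
$$|p|h_n=v\ \cK*(G_n\1_{I_n})+O(e_n)\quad\hbox{on }I_n.$$
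Taking the scalar product with $\chi$ and using Lemma \ref{neck}, we find bounded sequences $A_n$, $A_n'$ such that, on $I_n$,
\begin{equation}\label{mid}
G_n=A_ne^{is_0t}+A_n'e^{-is_0t}+O(e_n),\qquad|p|h_n=vG_n+O(e_n).
\end{equation}
We may assume that $A_n$, $A_n'$ and $e^{is_0L_n}$ converge. Letting $n\to\infty$ in (\ref{mid}), first with $t$ fixed and then with $t+L_n$ fixed, gives
\begin{gather*}
A(h_\infty)=\lim A_n,\qquad A'(h_\infty)=\lim A_n',\\
A=\lim A_ne^{-is_0L_n},\qquad A'=\lim A'_ne^{is_0L_n}.
\end{gather*}
By Proposition \ref{flux}, $A'=\zeta A\lim e^{2is_0L_n}$. In view of (\ref{AA}) and (\ref{u}), this says that $c+ib\coth\pi s_0=u\,(c-ib\coth\pi s_0)$. This proves (ii).

Let now $b=0$. Then $c=0$, so that $Y=0$, $A(h_\infty)=0$, and $A_n,A_n'\to0$. We claim that $h_\infty=0$. Let $\phi_n=\cM^{-1}h_n$ and $\phi_\infty=\cM^{-1}h_\infty$, each with its own value of $\lambda$. We pair the equation for $h_n$ with $\phi_\infty$. All the integrals converge, by (\ref{dec}) and Proposition \ref{T}(i). We use the symmetry of $\cS$, the relation $\cS\phi_\infty=h_\infty$, and $M_\lambda-M_1=(\lambda^{-1}-1)U$. The result is
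$$(\lambda_n^{-1}-1)\int\langle\phi_\infty,U\phi_n\rangle\,dp=b_n\int\langle\phi_\infty,f_{\lambda_n}\rangle\,dp .$$
By (\ref{source}) and (\ref{dec}), the right hand side is $O(|b_n|p_0)$. Since $p_0\le C|\lambda_n-1|$, the integral on the left tends to zero. The region $|p|<r$ contributes $O(r^{1/20})$ to that integral, uniformly in $n$. On the remaining region we pass to the limit by local convergence. So $\int\langle\phi_\infty,U\phi_\infty\rangle\,dp=0$, and the claim follows from Proposition \ref{zero}.

It remains to estimate the norm. Fix $T>1$, and consider $p^2(|p|+p_0)^{-1}\|h_n(p)\|$ with $t=\log|p|$.
\begin{itemize}
\item For $-T\le t\le\log R$ it tends to zero uniformly, because $h_\infty=0$.
\item For $|t+L_n|\le T$ it tends to zero uniformly, by (\ref{model}) and $Y=0$.
\item Between these ranges it is $o(1)+O(e^{-9T/10})$, by (\ref{mid}).
\item For $t<-L_n-T$ it is $o(1)+O(e^{-T})$, by Proposition \ref{T}(ii).
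\end{itemize}
Its supremum therefore tends to zero. Interpolation with the $C^{3/4}$ bound of Proposition \ref{T}(ii) gives the same for the weighted $C^{1/2}$ norms. Finally, $h_n\to0$ in $L^2(|p|>R)$ by local convergence.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorems \ref{main1} and \ref{main2}]
We consider only the values of $\lambda$ allowed in the statements. For $\lambda$ close enough to $1$, every solution of $h=bf_\lambda+\cT_\lambda h$ satisfies $\|h\|_\lambda\le C|b|$. Otherwise there would be solutions with $\lambda_n\to1$, $\|h_n\|_{\lambda_n}=1$ and $b_n\to0$, contradicting Proposition \ref{lim}(iii).

In particular $1-\cT_\lambda$ is injective, and Proposition \ref{thr} applies. The limits $\alpha_j$ exist, and
$$\alpha_j=48\pi^2\kappa^{-4}\cF_j(h_\lambda),\qquad h_\lambda=f_\lambda+\cT_\lambda h_\lambda,\qquad\|h_\lambda\|_\lambda\le C .$$
It suffices to prove the asymptotic formulas along a subsequence of an arbitrary sequence $\lambda_n\to1$. We may thus use Proposition \ref{lim} with $b=1$.

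Let $\sigma=1$. By Lemma \ref{two}, $\cF_0(h_{\lambda_n})\to8\sqrt3\,|Y(0)|^2$. Since $384\sqrt3\,\pi^2|W(0)|=C_0$, Proposition \ref{IR}, (\ref{const}) and (\ref{c}) give
\begin{equation}\label{f1}
\kappa^4\alpha_0\to C_0\sinh^2(\pi s_0)\,|c+i|^2=C_0\,\frac{|e^{-\pi s_0}+e^{\pi s_0}u|^2}{|1-u|^2}.
\end{equation}
For either sign, (\ref{AA}), (\ref{const}) and (\ref{c}) give
$$|A(h_\infty)|^2=\frac{2\pi\,|W(0)|\coth\pi s_0}{w_1\,\theta^2\,|1-u|^2}\ne0 .$$
So $A$ does not vanish identically on $\cN$. If $N=0$, Proposition \ref{flux} then forces $|\zeta|=1$, that is, $\eta=0$. In general $\cF(h_{\lambda_n})\to\cF(h_\infty)$, and the same proposition yields
\begin{equation}\label{f2}
\kappa^4\sum_{j=1}^N\alpha_j\to C_0\coth(\pi s_0)\,\frac{1-e^{-4\eta}}{\theta^2\,|1-u|^2}.
\end{equation}
To conclude we use $a\kappa\to1$, (\ref{u}), and the identities
\begin{align*}
|1-e^{-2\mu+2i\Theta}|^2&=4e^{-2\mu}(\sinh^2\mu+\sin^2\Theta),\\
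|1+e^{-2\mu+2i\Theta}|^2&=4e^{-2\mu}(\sinh^2\mu+\cos^2\Theta).
\end{align*}
They turn (\ref{f1}) into (\ref{shallow}). They turn (\ref{f2}) into (\ref{deep}) when $\theta=e^{\pi s_0}$, and into (\ref{neg}) when $\theta=1$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{two}.}

The kernel of $v(-\Delta+k^2)^{-1}v$ is $v(x)e^{-k|x-x'|}v(x')/(4\pi|x-x'|)$. By (V1) it is of class $C^2$ on $\re k\ge0$ in Hilbert--Schmidt norm, and
$$M_\lambda(k)=M_1(0)+(\lambda^{-1}-1)U+\frac k{4\pi}\,v\otimes v+O(|k|^2).$$
The self adjoint Fredholm operator $M_1(0)$ is invertible on $\chi^\perp$. For real $k$ and $\lambda-1$ small, the Schur complement formula gives
$$M_\lambda(k)^{-1}=m^{-1}\,\tilde\chi\otimes\tilde\chi+\tilde M,$$
where $m$, $\tilde\chi$, $\tilde M$ are $C^2$ functions of $(k,\lambda)$, and
$$\tilde\chi=\chi+O(k+|\lambda-1|),\qquad m=k-c_2(\lambda-1)+O(k^2+|\lambda-1|^2).$$
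Here $c_2=\langle\chi,U\chi\rangle=\langle v\chi,(-\Delta)^{-1}v\chi\rangle>0$. For $\lambda>1$ let $\kappa$ be the zero of $m(\cdot,\lambda)$, and for $\lambda\le1$ let $\kappa=-m(0,\lambda)$. In both cases $m/(k-\kappa)$ is uniformly Lipschitz in $k$ and equals $1+O(k+|\kappa|)$. The statements on $Q_\lambda$ follow. The value of $\chi_0\otimes\chi_0$ is obtained by comparing residues with (\ref{tmat}).\qed

\subsection{Proof of Proposition \ref{T}.}

(i) For $|q|\le2$ we have $\cM^{-1}h=Q_\lambda(k)h/(k-\kappa-i0)$, with $k=\frac{\sqrt3}2|q|$. On a shell $r\Omega$ with $r\le R$ whose distance to the poles is at least $r/8$, it follows that $\|\cM^{-1}h\|\le Cr^{-2}$. On the other shells we use the elementary bound
$$\Big|\int\frac{g_1(q)\,dq}{|q|-\rho-i0}\Big|\le C_\nu\,r^2\,\|g_1(r\,\cdot)\|_{C^\nu},\qquad{\rm supp}\,g_1\subset r\Omega .$$
There $\|h(r\,\cdot)\|_{C^{1/2}}\le C/r$, and (i) follows.

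(ii) Let $|p|\sim r$ and $|q|\sim\rho$, with $r,\rho\le R$. Then
$$\|S\|+r\|\nabla_pS\|+\rho\|\nabla_qS\|\le C(r^2+\rho^2)^{-1}.$$
A mixed second difference of $S$ is bounded by the smaller of the two bounds for the first differences. So $S$ is simultaneously $C^{3/4}$ in $p/r$ and $C^{1/4}$ in $q/\rho$, with norm $C(r^2+\rho^2)^{-1}$. This also justifies exchanging the order of the singular integrals in Sections 3 and 4.

We split $|q|\le R$ into shells, with radii $\rho$ in geometric progression, by a smooth partition of unity. By (i), these contribute at most $C\sum_\rho\rho/(r^2+\rho^2)\le C/r$ to the $C^{3/4}$ norm. For $|p|>R$ they contribute $O(|p|^{-2})$, which is square integrable.

For $|q|>R$ the operator $\cM^{-1}$ is bounded. If moreover $|p|\le R$, then $\|S\|+\|\nabla_pS\|\le C|q|^{-2}$, and the Cauchy--Schwarz inequality applies. Finally, $\1_{|p|>R}\,\cS\,\1_{|q|>R}$ is compact on $L^2$. Indeed, the part of it with $H_0\le\Lambda$ is Hilbert--Schmidt, and the rest has norm $O(1/\Lambda)$.

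(iii) The region $|q|>1$ contributes $O(1)$ to $\cT_\lambda h(p)$. For $|q|<1$ we replace $v_{q+p/2}$ and $v_{p+q/2}$ by $v$, and $Q_\lambda$ by $\chi\otimes\chi$. In the variables $(t,\omega)$ this produces the main term of (\ref{model}). On the shell of radius $\rho$, the change in the numerator is $O(|p|+\rho+p_0)$ in the scaled Lipschitz norm. As in (i), the error in (\ref{model}) is at most
$$C|p|+C|p|\sum_{\rho\le1}\frac{\rho\,(|p|+\rho+p_0)}{p^2+\rho^2}\le C|p|\log(2/|p|)+Cp_0 .$$

(iv) Fix $p\ne0$. The regions $|q|<\rho$ and $|q|>1/\rho$ contribute $o(1)$ to $\cT_\lambda h(p)$ as $\rho\to0$, uniformly in $h$ and $\lambda$. On the remaining region the vectors $v_{q+p/2}$ can be approximated, in $C^{1/4}$ with respect to $q$, by vectors in a fixed finite dimensional subspace. So the values $\cT_\lambda h(p)$ lie in a compact subset of $\hh$. With (ii) and the Arzel\`a--Ascoli theorem, this gives compactness in $C^{1/2}$ on annuli. Compactness in $L^2(|p|>R)$ follows from the same argument, the bound $O(|p|^{-2})$, and the end of the proof of (ii).

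If $\lambda\ne1$ is fixed, (ii) shows that the scales $r<\rho$ contribute $O(\rho/p_0)$ to $\|\cT_\lambda h\|_\lambda$. Thus $\cT_\lambda$ is compact. The identification of the limit follows from Lemma \ref{two} and (\ref{tmat}), because a Cauchy integral depends continuously on its pole and on its H\"older density.\qed

\subsection{Proof of Proposition \ref{thr}.}

The first assertion is the Fredholm alternative. In what follows $\lambda$ is fixed, and the constants may depend on it. Let $r_1=p_0/2$, and let $\cY$ be the space with norm
$$\sup_{|p|<r_1}\|h\|+\|h\|_{C^{1/2}(r_1\le|p|\le R)}+\|h\|_{L^2(|p|>R)} .$$
The operator $\cM^{-1}$ is bounded on $|q|\le r_1$, and $\int_{|q|<r_1}\|S(p,q)-S(p',q)\|\,dq\le C|p-p'|^{3/4}$. So $\cT_\lambda$ is compact on $\cY$. Its range consists of functions that are $C^{3/4}$ on $|p|\le R$, and is thus contained in $X_\lambda$. Hence $1-\cT_\lambda$ is invertible on $\cY$.

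\medskip\noindent
{\it Step 1: the amplitude.} Let $E>0$ be small, $z=E+i\epsilon$ with $0\le\epsilon\le E$, and $q_*=p_j(E)\omega$. Let $g_E(p)=(2\pi)^3S_E(p,q_*)\chi_j$. Its denominator is $(p+q_*/2)^2+\kappa_j^2$, and $g_E$ is the transform of $v(\Sigma-1)[\varphi_je^{iq_*\cdot y}]$. Consider
\begin{equation}\label{fadz}
h_z=g_E+\cS_z\cM_z^{-1}h_z .
\end{equation}
Suppose that $\epsilon>0$ and that $h_z\in L^2$ is a solution. Put $\phi_z=\cM_z^{-1}h_z$ and $\psi=\varphi_je^{iq_*\cdot y}+(H_0-z)^{-1}v\phi_z$. Then $v(\Sigma-1)\psi=h_z$, and therefore
\begin{align*}
-\lambda V(x)\Sigma\psi&=v\chi_je^{iq_*\cdot y}+v\phi_z,\\
(H_0-z)\psi+\lambda V(x)\Sigma\psi&=-i\epsilon\,\varphi_je^{iq_*\cdot y}.
\end{align*}
Applying $\Sigma$ to the second identity shows that $\Sigma\psi=\Psi^\epsilon_{j,\omega}$. In the first identity, the term $v\chi_je^{iq_*\cdot y}$ does not contribute on the energy shell, since $\frac34q_*^2>E$. The expression under the limit in (\ref{ampl}) is thus
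\begin{equation}\label{amp2}
-\frac13\sum_{i=1}^3\langle v_{\xi_i},\phi_z(P_i)\rangle,
\end{equation}
where $P_i$ is the momentum of particle $i$ and $\xi_i$ is the relative momentum of the other two. Let $\delta=2\sqrt E$ and $D=\{|p|<\delta\}$. On the shell, each $P_i$ has a density proportional to $(E-\frac34P_i^2)_+^{1/2}$. This density is supported in $D$ and bounded by $C/|D|$. So the mean square of (\ref{amp2}) over the shell is controlled by that of $\phi_z$ over $D$.

\medskip\noindent
{\it Step 2: solution of {\rm(\ref{fadz})}.} Let $\cY_E$ be defined like $\cY$, except that on $D$ the supremum is replaced by the root mean square. We claim that
\begin{equation}\label{small}
\|\cS_z\cM_z^{-1}-\cT_\lambda\1_{D^c}\|_{\cY_E\to\cY_E}\to0\quad\hbox{as }E\to0,
\end{equation}
uniformly for $0\le\epsilon\le E$.

For $p,q\in D$ we argue as in \cite{IO}, and write the inverse of the denominator of $S_z$ as $i\int_0^\infty e^{iz\tau}e^{-i\tau(p^2+q^2+p\cdot q)}d\tau$. The kernel $e^{-i\tau(p^2+q^2+p\cdot q)}$ has norm at most $\min(|D|,(2\pi/\tau)^{3/2})$ on $L^2(D)$. For fixed $x,x'$, the factor $\cos((q+p/2)\cdot x)\cos((p+q/2)\cdot x')$ is an average of four products of a unimodular function of $p$ and one of $q$. Hence $\|\1_D\cS_z\1_D\|\le C\delta$, and this operator is norm continuous in $z$ up to the real axis.

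If $p$ or $q$ is outside $D$, then $p^2+q^2+p\cdot q\ge3E$. So
$$\|S_z\|\le C(p^2+q^2)^{-1},\qquad\|S_z-S\|\le CE(p^2+q^2)^{-2},$$
with corresponding bounds on the first derivatives. The region $q\in D$ therefore contributes $O(\delta^3/p^2)=O(\delta)$ at the points $p\notin D$. On $|q|\le r_1$ we have $\|\cM_z^{-1}-\cM^{-1}\|\le C\delta$, so the region $\delta\le|q|\le r_1$ contributes $O(\delta)$ to (\ref{small}). On $|q|\ge r_1$ we use (\ref{tmat}). Its regular part is Lipschitz in $z$. Its poles give Cauchy integrals of H\"older densities, which are H\"older continuous in $z$ up to the real axis. This proves (\ref{small}). It also shows that, for fixed $E$, $\cS_z\cM_z^{-1}$ is norm continuous in $\epsilon\in[0,E]$.

The operator $\cT_\lambda\1_{D^c}$ is uniformly bounded from $\cY_E$ to $\cY$, and $\|\cT_\lambda\1_D\|_{\cY\to\cY}\to0$. So $1-\cT_\lambda\1_{D^c}$ has a uniformly bounded inverse on $\cY_E$. By (\ref{small}), for small $E$ the equation (\ref{fadz}) has a unique solution in $\cY_E\subset L^2$, and this solution is continuous in $\epsilon\in[0,E]$. The limit (\ref{ampl}) therefore exists.

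Let $h_\omega=(1-\cT_\lambda)^{-1}g_0\in\cY$, which is continuous at $p=0$. Since $g_E\to g_0$ in $\cY$, we also have $\|h_E-h_\omega\|_{\cY_E}\to0$. By (\ref{amp2}), uniformly in $\omega$,
\begin{equation}\label{lim0}
\big\langle|T_{j,\omega}|^2\big\rangle_E\to|\langle M_\lambda(0)^{-1}v,h_\omega(0)\rangle|^2 .
\end{equation}

\medskip\noindent
{\it Step 3: reciprocity.} Let $[f,g]=(2\pi)^{-3}\int\langle\overline{f(p)},g(p)\rangle\,dp$. Both $\cS$ and $\cM^{-1}$ are symmetric for this bilinear form. Let $h$ solve (\ref{fad}) and let $q_*=p_j\omega$. Pair the equation for $h_\omega$ with $\cM^{-1}h$, and the equation for $h$ with $\cM^{-1}h_\omega$. The integrals converge at the origin, because $h_\omega$ is bounded there and $h=O(|p|^{-2})$. Subtracting gives
$$[\cM^{-1}h,g_0]=[\cM^{-1}h_\omega,h^0].$$
By the definitions of $g_0$ and $h^0$, this reads
$$\langle\chi_j,(h-h^0)(q_*)\rangle=\langle M_\lambda(0)^{-1}v,(h_\omega-g_0)(0)\rangle .$$
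The terms containing $h^0$ and $g_0$ are equal, by the symmetry of $S$. So the limit in (\ref{lim0}) is $|\langle\chi_j,h(p_j\omega)\rangle|^2$. Together with (\ref{rate}), this gives $\alpha_j(E)\to\cF_j(h)$.\qed

\end{document}
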